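\documentclass{amsart}
\usepackage{amsthm}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\SSS}{{\mathfrak S}}
\newcommand{\MM}{{\mathfrak M}}
\newcommand{\mm}{{\mathfrak m}}

\begin{document}

\title{Goldbach numbers in thin sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Elliott--Halberstam conjecture, we prove that the Hardy--Littlewood formulae for sums and for differences of two primes have at most $X^{\epsilon}$ exceptions among the even numbers up to $X$. If the primes have the slightly larger level of distribution $x^{1-(\log\log x)^{-A}}$, for a suitable constant $A$, we show that every large even integer is a sum of two primes and two powers of $2$, with the expected number of representations. Neither result assumes any cancellation of the M\"obius function on shifted primes.
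\end{abstract}

\maketitle

\section{Introduction}
Call a positive integer a Goldbach number if it is a sum of two primes. For an even number $2\le M\le X$, put
$$R_{-}(M)=\sum_{n<M}\Lambda(n)\Lambda(M-n),\qquad R_{+}(M)=\sum_{n\le X-M}\Lambda(n)\Lambda(M+n).$$
Hardy and Littlewood predicted that these sums are close to $\SSS(M)M$ and $\SSS(M)(X-M)$ respectively, where
$$\SSS(M)=\prod_{p\nmid M}\Big(1-\frac1{(p-1)^2}\Big)\prod_{p\mid M}\frac p{p-1}.$$
Even on the Elliott--Halberstam conjecture, the sieve determines each sum only up to an unknown factor between $0$ and $2$ \cite{Bom}. This is the parity problem. One response has been to play sums off against differences. On the generalised conjecture, Polymath \cite{Poly} showed that either there are infinitely many twin primes or large consecutive Goldbach numbers differ by at most $4$. Benatar \cite{Ben}, assuming only a level of distribution beyond $1/2$, showed that either the Goldbach numbers have bounded gaps or all but $O(X^{1-c})$ even numbers up to $X$ are infinitely often a difference of two primes. Here we obtain conclusions that involve no alternative. The first says that the unknown factor is essentially $1$ outside a very thin set.

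\begin{theorem}\label{main}
Let $0<\epsilon,\delta<1$. There is a $\theta=\theta(\epsilon,\delta)<1$ such that the hypothesis EH$[\theta]$ (see Section \ref{sievesection}) has the following consequence. For large $X$, all but at most $X^{\epsilon}$ even numbers $M\le X$ satisfy both
\begin{itemize}
\item[(i)] $|R_-(M)-\SSS(M)M|\le\delta\,\SSS(M)X$,
\item[(ii)] $|R_+(M)-\SSS(M)(X-M)|\le\delta\,\SSS(M)X$.
\end{itemize}
In particular, on the Elliott--Halberstam conjecture, the number $E(X)$ of even integers up to $X$ which are not Goldbach numbers satisfies
$$E(X)\ll_\epsilon X^{\epsilon}\qquad\text{for every }\epsilon>0.$$
\end{theorem}

Hardy and Littlewood \cite{HL} deduced $E(X)\ll X^{1/2+\epsilon}$ from the Generalised Riemann Hypothesis (GRH), and Montgomery and Vaughan \cite{MV} proved the first unconditional power saving. OpenAI's zero-free half-plane for Dirichlet $L$-functions \cite{OAI} was followed by the exponent $7/12$ of Pintz and Alth\"ofer \cite{PA} and the exponent $1/2$ of Li and Liu \cite{LiLiu}. We also use that half-plane. Conditional routes past the parity problem, such as that of Murty and Vatwani \cite{MuVa}, usually add a hypothesis on the M\"obius function at shifted primes. No such hypothesis is made here.

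A thinner set of shifts occurs in Linnik's approximation to Goldbach's conjecture \cite{Lin}, which states that every large even number is a sum of two primes and boundedly many powers of $2$. Seven powers suffice on GRH \cite{HBP}, \cite{PR1} and eight suffice unconditionally \cite{PR2}; see \cite{JT} for recent refinements. With a little uniformity in the Elliott--Halberstam conjecture, two are enough.

\begin{theorem}\label{linnik}
Assume the hypothesis EH$^{\dagger}$ of Section \ref{sievesection}. Then every sufficiently large even number $N$ can be written as
$$N=p+p'+2^a+2^b$$
with $p,p'$ prime and $a,b\ge1$. More generally, fix $c>0$ and let $\mathcal U\subset[1,N/4]$ be a set of at least $c\log N$ integers of the same parity, each at least twice the preceding one. Then
\begin{equation}\label{linnikasymp}
\sum_{u,v\in\mathcal U}R_-(N-u-v)=\Big(1+O_c\Big(\frac1{\log\log N}\Big)\Big)\sum_{u,v\in\mathcal U}\SSS(N-u-v)\,(N-u-v).
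\end{equation}
\end{theorem}

Both proofs start from Bombieri's asymptotic sieve \cite{Bom}, which moves the parity problem from the primes to integers having a fairly small prime factor. As in the work of Matom\"aki and Radziwi\l\l\ \cite{MR}, such a factor produces a bilinear form. The central step, Lemma \ref{noncon}, shows that the Fourier transform of this form cannot concentrate on the large spectrum of a set of shifts, away from the major arcs. For the set in Theorem \ref{linnik} the remaining frequencies matter as well, and we handle them with Wigner's trace method.

\begin{remark}
Both theorems are conditional, and they fall short of the two alternatives in \cite{Ben}. We do not obtain bounded gaps between Goldbach numbers. Also, the exceptional set in (ii) depends on $X$, so (ii) does not show that any given difference occurs infinitely often.
\end{remark}

\begin{notation}
The letters $p,q,q'$ denote primes, and $P^-(n)$ is the least prime factor of $n$, with $P^-(1)=\infty$. We write $*$ for Dirichlet convolution, $c_u(n)$ for the Ramanujan sum, $\T=\R/\Z$, $e(x)=e^{2\pi ix}$ and $\widehat f(\xi)=\sum_nf(n)e(n\xi)$. The distance from $x$ to $\Z$ is $\|x\|$. Throughout, $X$ is large and $\LL=\log X$. The functions $1_X$ and $\Lambda_X$ are the restrictions of $1$ and $\Lambda$ to $[1,X]$. Recall that $1\le\SSS(M)\ll\log\LL$ for even $2\le M\le X$.
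\end{notation}

\section{Sieving for a bilinear form}\label{sievesection}
\subsection{Parameters and hypotheses}
Let $k_0$ be a large absolute constant. We work with two parameters satisfying
\begin{equation}\label{range}
k_0\le k\le\log\LL,\qquad k^2\le K\le e^{k/10},
\end{equation}
and all estimates in this section are uniform in them. Put
$$s=\frac K{\LL},\qquad \tau=\frac1{Kk^3},\qquad z=X^{1/(Kk^4)},\qquad Z=X^{k/K},\qquad Q_0=z^{1/100}.$$
Then $Z\le X^{1/k}$ and $\log z\ge\LL^{4/5}$. In particular, fixed powers of $\LL$ are $z^{o(1)}$.

{\bf The hypotheses EH$[\theta]$ and EH$^\dagger$.} We say that EH$[\theta]$ holds if
\begin{equation}\label{EH}
\sum_{d\le X^{\theta}}\ \max_{x\le X}\ \max_{(a,d)=1}\Big|\sum_{\substack{n\le x\\ n\equiv a\,(d)}}\Lambda(n)-\frac x{\varphi(d)}\Big|\ll_C\frac X{\LL^{C}}
\end{equation}
for every $C>0$. The Elliott--Halberstam conjecture asserts this for each fixed $\theta<1$. We say that EH$^\dagger$ holds if \eqref{EH} is true with
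$$\theta=1-(\log\log X)^{-A},\qquad A=10^7.$$
The value of $A$ has not been optimised. The known failures of \eqref{EH} concern much larger moduli \cite{FGHM}.

{\bf Primes twisted by characters.} By \cite{OAI}, no Dirichlet $L$-function has a zero with real part exceeding $7/8$. The half-plane to the right of $11/12$ is enough for us. Perron's formula then gives, in the usual way,
\begin{equation}\label{qrh}
\sum_{n\le x}\Lambda(n)\chi(n)n^{it}=1_{\chi=\chi_0}\frac{x^{1+it}}{1+it}+O(x^{15/16})
\end{equation}
for $z\le x\le X$, $|t|\le X^3$ and every character $\chi$ of modulus at most $X$.

We now define the bilinear forms. Let $h$ be the multiplicative function
$$h(n)=\sum_{dm=n}\mu(d)m^{-s},$$
so that $h(p)=p^{-s}-1$ and $|h|\le1$. Let $P$ run over the numbers $2^iz\le Z$ with $i\ge0$, and let $\omega_P(m)$ count the distinct prime factors of $m$ in $(P,2P]$. Let $\alpha_P$ be the restriction of $h$ to the primes in $(P,2P]$, and set
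$$\beta_P(m)=\frac{h(m)}{1+\omega_P(m)}\,1_{m\le X/P}\,1_{P^-(m)>P},\qquad F_P=\alpha_P*\beta_P,\qquad B=-\frac1s\sum_PF_P.$$
We have $|F_P|\le1$, and $F_P(n)$ vanishes unless $n\le2X$ and $P<P^-(n)\le2P$. If $n\le X$ is squarefree and $P<P^-(n)\le 2P$, then $F_P(n)=h(n)$; this is Ramar\'e's identity. Thus $|B|\le1/s$, and by the upper bound sieve
\begin{equation}\label{Bnorm}
\|B\|_2^2\ll\frac X{s^2\log z}=\frac{X\LL k^4}K.
\end{equation}

\subsection{Reduction to the minor arcs}
Given an even $2\le M\le X$ and a sign $\sigma$, write $Y=M-1$ if $\sigma=-$ and $Y=X-M$ if $\sigma=+$. The next lemma is the only place where a hypothesis is used.

\begin{lemma}\label{sieve}
Suppose that \eqref{EH} holds with $\theta=1-\tau/2$. Put $b(n)=\Lambda(M+\sigma n)-\SSS(M)$. Then
$$R_\sigma(M)=\SSS(M)Y+\sum_{n\le Y}b(n)B(n)+O\big(\SSS(M)X/k\big).$$
\end{lemma}

\begin{proof}
Write $\SSS=\SSS(M)$, and let $\varrho$ be the indicator function of the condition $P^-(n)>z$. The function $G(m)=(m^{-s}-1)/s+\log m$ is increasing for $m\ge1$, and
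$$0\le G(m)\le\min(\log m,\ s\log^2m).$$
For $n>1$ we have $\Lambda(n)=(\mu*G)(n)-h(n)/s$. The prime number theorem and the bound $b(n)\ll\LL$ therefore give
\begin{equation}\label{split}
R_\sigma(M)-\SSS Y=\sum_{dm\le Y}\mu(d)\varrho(d)\varrho(m)G(m)b(dm)-\frac1s\sum_{n\le Y}\varrho(n)h(n)b(n)+O(\SSS X/\LL).
\end{equation}

Let $V=\prod_{p\le z}(1-1/p)\asymp Kk^4/\LL$, and let $a(n)$ stand for either $\Lambda(M+\sigma n)$ or the constant $\SSS$. We claim that, for $x\le Y$ and $d\le X^{1-\tau}$ with $\varrho(d)=1$,
\begin{equation}\label{FL}
\sum_{m\le x/d}\varrho(m)a(dm)=\SSS V\frac xd\big(1+O(e^{-k/2})\big)+O(r_d),\qquad\sum_dr_d\ll X\LL^{-10},
\end{equation}
where $r_d$ does not depend on $x$. To see this, apply the fundamental lemma \cite[Lemma 6.3]{IK} with level $z^{k/2}=X^{\tau/2}$. For the constant sequence the claim is immediate. For the other sequence, suppose first that $(d,M)=1$. The main term is
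$$\frac x{\varphi(d)}\prod_{p\le z,\ p\nmid M}\Big(1-\frac1{p-1}\Big)=\SSS V\frac xd\big(1+O(\LL/z)\big).$$
The moduli that occur are $dd'\le X^{1-\tau/2}$, with $d'$ composed of primes up to $z$, and each occurs once. Those coprime to $M$ are covered by \eqref{EH}, and each of the others contributes $O(\LL)$. If $(d,M)>1$, the left side of \eqref{FL} is $O(\LL)$. The reciprocals of these $d$ sum to $O(\LL^2/z)$, so their main terms may be absorbed into $r_d$. This proves the claim.

In the first sum of \eqref{split}, the terms with $m>X^\tau$ have $d\le X^{1-\tau}$. By \eqref{FL} and partial summation they contribute
$$\ll\LL\,\SSS VXe^{-k/2}\sum_{d\le X}\frac{\varrho(d)}d+\frac X{\LL^{9}}\ll\SSS XK^2k^8e^{-k/2}+\frac X{\LL^{9}}\ll\frac{\SSS X}k.$$
For $m\le X^\tau=z^k$ we have $G(m)\le\LL/(Kk^6)$. Taking absolute values and using \eqref{FL} with the roles of $d$ and $m$ exchanged, we bound these terms by
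$$\ll\frac{\LL}{Kk^6}\,\SSS VX\sum_{m\le z^k}\frac{\varrho(m)}m+\frac X{\LL^9}\ll\frac{\SSS X}k.$$

Finally, $-\varrho h/s$ and $B$ agree on $[1,X]$, except at $O(X/z)$ non-squarefree integers and at integers with $P^-(n)>Z$. The former are negligible. By the upper bound sieve, the latter contribute $\ll\SSS X/(s\log Z)=\SSS X/k$.
\end{proof}

For $Q\le X^{1/100}$, let $\MM(Q)\subset\T$ be the union of the disjoint arcs $|\xi-a/u|\le Q/X$ with $u\le Q$ and $(a,u)=1$. Put $\mm=\T\setminus\MM(Q_0)$. For $Q\ge Q_0$ and $0<|d|\le X^2$, Rankin's trick gives
\begin{equation}\label{rankin}
\sum_{u>Q}\frac{\mu^2(u)|c_u(d)|}{\varphi(u)^2}\ll Q^{-1/2}\prod_{p\mid d}\Big(1+\frac{p^{1/2}}{p-1}\Big)\le Q^{-1/2}e^{O(\sqrt\LL)}\ll Q^{-1/3}.
\end{equation}
The following estimates come from \eqref{qrh} and are proved in the appendix.

\begin{lemma}\label{characters}
Let $F=F_P$, $Q=P^{1/100}$, $\kappa=10^{-3}$ and $\Delta=P^{\kappa-1}$.
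\begin{itemize}
\item[(a)] If $u\le Q$, $(a,u)=1$ and $|\gamma|\le Q/X$, then
$$\widehat F\Big(\frac au+\gamma\Big)=\frac{\mu(u)}{\varphi(u)}\widehat F(\gamma)+O\Big(\frac X{Q^{4}}\Big),\qquad
\widehat{\Lambda_X}\Big(\frac au+\gamma\Big)=\frac{\mu(u)}{\varphi(u)}\widehat{1_X}(\gamma)+O\Big(\frac X{Q^{4}}\Big).$$
\item[(b)] If $1\le W\le Q$, then
$$\int_{W/X<|\gamma|\le\Delta}|\widehat F(\gamma)|^2\,d\gamma\ll\frac{X\LL^2}W.$$
\item[(c)] For every integer $1\le r\le4X/P$,
$$\int_{\|r\xi\|\le\Delta,\ \xi\notin\MM(Q)}|\widehat F(\xi)|^2\,d\xi\ll XQ^{-1/3}.$$
\end{itemize}
\end{lemma}

\begin{proposition}\label{formula}
Suppose that \eqref{EH} holds with $\theta=1-\tau/2$. Then, for every even $2\le M\le X$,
$$R_\sigma(M)=\SSS(M)Y+\int_{\mm}\widehat{\Lambda_X}(\xi)\widehat B(-\sigma\xi)e(-M\xi)\,d\xi+O\big(\SSS(M)X/k\big).$$
\end{proposition}

\begin{proof}
Let $F=F_P$. The integral of $\widehat{\Lambda_X}(\xi)\widehat F(-\sigma\xi)e(-M\xi)$ over $\T$ equals $\sum_{n\le Y}\Lambda(M+\sigma n)F(n)$. The set $\MM(Q_0)$ has measure $O(Q_0^3/X)$, so by Lemma \ref{characters}(a) its contribution is
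$$\sum_{u\le Q_0}\frac{\mu^2(u)c_u(M)}{\varphi(u)^2}\int_{|\gamma|\le Q_0/X}\widehat{1_X}(\gamma)\widehat F(-\sigma\gamma)e(-M\gamma)\,d\gamma+O(X/Q_0).$$
The sum over $u$ is $\SSS(M)+O(Q_0^{-1/3})$ by \eqref{rankin}. By Cauchy--Schwarz and Parseval, completing the integral to $\T$ costs $O(XQ_0^{-1/2})$, and the completed integral is $\sum_{n\le Y}F(n)$. Hence
$$\sum_{n\le Y}b(n)F(n)=\int_{\mm}\widehat{\Lambda_X}(\xi)\widehat F(-\sigma\xi)e(-M\xi)\,d\xi+O(XQ_0^{-1/4}).$$
Multiply by $-1/s$, sum over the $O(\LL)$ values of $P$, and use Lemma \ref{sieve}.
\end{proof}

\subsection{A non-concentration estimate}
A set of shifts will enter only through the distribution $\nu$ of its differences. The next lemma requires no arithmetic structure of $\nu$. The prime variable in $F_P$ converts the large spectrum of $\nu$ into sets of the shape $\|r\xi\|\le\Delta$, to which Lemma \ref{characters}(c) applies.

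\begin{lemma}[Non-concentration estimate]\label{noncon}
Let $\nu$ be a probability measure on $\Z\cap[-X^2,X^2]$ with $\widehat\nu\ge0$. In the notation of Lemma \ref{characters},
\begin{align}
\int_{\T\setminus\MM(Q)}\widehat\nu\,|\widehat F|^2&\ll XP^{-\kappa}\qquad\text{provided that }\nu(0)\le P^{-2},\label{far}\\
\int_{\MM(Q)\setminus\MM(Q_0)}\widehat\nu\,|\widehat F|^2&\ll X\big(\LL\,\nu(0)+Q_0^{-1/3}\big).\label{near}
\end{align}
\end{lemma}

\begin{proof}
In this proof $q$ and $q'$ run over the primes in $(P,2P]$. Define
$$\nu_m=\sum_{q'}\nu(q'm),\qquad\Psi(\xi)=\sum_{0<|m|\le4X/P}\nu_m1_{\|m\xi\|\le\Delta},\qquad\mathcal G=\{\xi\in\T:\Psi(\xi)\le P^{-\kappa}\}.$$
A non-zero integer of size at most $8X$ has at most $\LL$ prime factors exceeding $P$, so
\begin{equation}\label{total}
\sum_{0<|m|\le4X/P}\nu_m\le\LL.
\end{equation}
Outside $\mathcal G$ we have $\widehat\nu\le1\le P^\kappa\Psi$. By Lemma \ref{characters}(c), this region contributes $\ll P^\kappa\LL XQ^{-1/3}\ll XP^{-\kappa}$ to \eqref{far}.

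It remains to bound $I=\int_{\mathcal G}\widehat\nu\,|\widehat F|^2$. With $\phi=1_{\mathcal G}\,\widehat\nu\,\overline{\widehat F}$ we have
$$I=\sum_m\beta_P(m)\sum_q\alpha_P(q)\int_\T\phi(\xi)e(qm\xi)\,d\xi.$$
Introduce the Fej\'er weights
$$w(m)=\max\Big(0,2-\frac{|m|}{\lceil X/P\rceil}\Big),\qquad v(n)=\max\Big(0,2-\frac{|n|}{\lceil2P\rceil}\Big),$$
whose Fourier transforms are non-negative. Cauchy--Schwarz in $m$ gives
$$I^2\le\frac XP\iint|\phi(\xi)\phi(\xi')|\sum_{q,q'}\widehat w(q\xi-q'\xi')\,d\xi\,d\xi'.$$
The kernel is symmetric in $\xi,\xi'$. Using $2|\widehat F(\xi)\widehat F(\xi')|\le|\widehat F(\xi)|^2+|\widehat F(\xi')|^2$, we deduce that
\begin{equation}\label{schur}
I\le\frac XP\ \sup_{\xi\in\mathcal G}\ \sum_{q,q'}\int_\T\widehat\nu(\xi')\,\widehat w(q\xi-q'\xi')\,d\xi'.
\end{equation}
By positivity we may replace $q$ by an arbitrary integer $n$ with weight $v(n)$. On expanding $\widehat w$, the sum in \eqref{schur} is then at most
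$$\sum_mw(m)\,\nu_m\,\widehat v(m\xi),\qquad\text{where}\quad\widehat v(x)\ll\min\big(P,\ P^{-1}\|x\|^{-2}\big).$$
The term $m=0$ is $\ll P^2\nu(0)\le1$. The other terms with $\|m\xi\|\le\Delta$ contribute $\ll P\Psi(\xi)\le P^{1-\kappa}$. The rest contribute $\ll\LL P^{1-2\kappa}$ by \eqref{total}. Hence $I\ll XP^{-\kappa}$, which proves \eqref{far}.

For \eqref{near}, write $\xi=a/u+\gamma$ and insert Lemma \ref{characters}(a). The error term contributes $O(XQ^{-5})$. On the domain of integration, either $|\gamma|>Q_0/X$ or $u>Q_0$. The first case contributes $O(X\LL^3/Q_0)$, by Lemma \ref{characters}(b) and the bound $\widehat\nu\le1$. In the second case we use
$$\sum_{(a,u)=1}\widehat\nu\Big(\frac au+\gamma\Big)\le\sum_d\nu(d)|c_u(d)|$$
to obtain a contribution
$$\ll\|F\|_2^2\sum_d\nu(d)\sum_{Q_0<u\le Q}\frac{\mu^2(u)|c_u(d)|}{\varphi(u)^2}.$$
The inner sum is $O(\LL)$ for $d=0$, and is $O(Q_0^{-1/3})$ otherwise by \eqref{rankin}.
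\end{proof}

\section{The exceptional set for sums and differences}\label{exceptionalsection}
In this section we deduce Theorem \ref{main} from Proposition \ref{formula} and Lemma \ref{noncon}. Fix $k\ge\max(k_0,3/\epsilon)$ so large that the error term in Proposition \ref{formula} is at most $\delta\SSS(M)X/2$ for large $X$. Take $K=k^2$ and $\theta=1-\tau/2$.

Suppose that more than $X^\epsilon$ even numbers $M\le X$ violate (i) or (ii). Then there is a set $S$ of at least $X^\epsilon/4$ of them which violate the same inequality in the same direction. The integral in Proposition \ref{formula} is real. For $M\in S$ it has a fixed sign and absolute value at least $\delta X/3$.

Let $\nu$ be the distribution of $M-M'$, where $M,M'$ are independent and uniform on $S$. Then $\widehat\nu=|\widehat{1_S}|^2/|S|^2$. Averaging over $S$ and applying Cauchy--Schwarz, we get
\begin{equation}\label{average}
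\frac{\delta X}3\le\int_\mm|\widehat{\Lambda_X}|\,|\widehat B|\,\widehat\nu^{\,1/2}\ll\frac{(X\LL)^{1/2}}s\sum_P\Big(\int_\mm\widehat\nu\,|\widehat{F_P}|^2\Big)^{1/2}.
\end{equation}
For large $X$ we have $\nu(0)=1/|S|\le X^{-2/k}=Z^{-2}$. Both parts of Lemma \ref{noncon} therefore apply to every $P$, and they show that each integral on the right is $O(Xz^{-\kappa})$. The right side of \eqref{average} is thus $O(X\LL^3z^{-\kappa/2})=o(X)$, a contradiction.

For the last assertion take $\delta=1/4$. If $X/2<M\le X$ satisfies (i), then $R_-(M)\ge X/4$. Proper prime powers contribute $o(X)$ to $R_-(M)$, so $M$ is a Goldbach number. Summing over dyadic ranges completes the proof.\hfill$\square$

\begin{remark}
When $\eta=1-\theta$ is small, one may instead take $k=10\log(1/\eta)$ and $K=1/(2k^3\eta)$. The same proof then shows that EH$[\theta]$ implies $E(X)\ll X^{C\eta\log^4(1/\eta)}$, with $C$ absolute.
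\end{remark}

\section{Two primes and two powers of two}\label{linniksection}
We now prove Theorem \ref{linnik}. Implied constants in this section may depend on $c$. Take
$$X=N,\qquad k=\log\LL,\qquad K=k^{10^6}.$$
For large $N$ these satisfy \eqref{range}, and EH$^\dagger$ supplies \eqref{EH} with $\theta=1-\tau/2$. Write $L=|\mathcal U|\asymp\LL$ and $U=\widehat{1_{\mathcal U}}$. Each number $N-u-v$ is even and lies in $[X/2,X]$. Summing Proposition \ref{formula} over these numbers, we see that \eqref{linnikasymp} follows from
\begin{equation}\label{goal}
\int_\mm|\widehat{\Lambda_X}|\,|\widehat B|\,|U|^2\ll\frac{XL^2}k.
\end{equation}
Let $D$ be the least odd integer exceeding $k^{13}$, and put
$$\mathcal E=\{\xi\in\T:|U(\xi)|>L/D\}.$$
We treat $\mathcal E$ and its complement separately.

\subsection{The large values}
\begin{lemma}\label{high}
For every $P$ we have $\int_{\mm\cap\mathcal E}|\widehat{F_P}|^2\ll X\LL^{-10}$.
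\end{lemma}

\begin{proof}
For an integer $1\le t\le X$, let $\nu^{(t)}$ be the probability measure with Fourier transform $|U/L|^{2t}$. This transform is at least $D^{-2t}$ on $\mathcal E$. Zygmund's inequality for lacunary series \cite[Chapter V, \S8]{Zyg} states that $\|U\|_{2t}\ll\sqrt{tL}$, so
$$\nu^{(t)}(0)\le(Ct/L)^t$$
for an absolute constant $C$.

First take $t=\lceil4\log P/\log K\rceil\le5\log P/\log K$. As $\log P\le k\LL/K$, we have $Ct/L\le K^{-1/2}$, and hence $\nu^{(t)}(0)\le P^{-2}$. As $D\le k^{14}$, we also have $D^{2t}\le P^{140/10^6}\le P^{\kappa/2}$. By \eqref{far}, the set $\mathcal E\setminus\MM(P^{1/100})$ contributes $O(XP^{-\kappa/2})$.

Next take $t=20$. By \eqref{near}, the rest of $\mm\cap\mathcal E$ contributes $\ll D^{40}X(\LL^{-19}+Q_0^{-1/3})$. Both bounds are $O(X\LL^{-10})$.
\end{proof}

\subsection{A random matrix attached to the sieve}
On the complement of $\mathcal E$, Parseval's identity loses almost a factor of $\LL$. We recover this loss from the fact that $B$ is supported on a sifted set. Put
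$$j=20D,\qquad m=\lfloor jk^2\rfloor,\qquad y=e^m.$$
Let $\mathcal R$ be the set of integers with no prime factor in $(y,z]$, which contains the support of $B$. Write
$$\varpi=\prod_{y<p\le z}\Big(1-\frac1p\Big),\qquad\Gamma=L\varpi\asymp Dk^6K,\qquad f=1_{\mathcal R}-\varpi.$$
For $x\in\Z$, let $H_x$ be the symmetric matrix indexed by $\mathcal U$ with zero diagonal and with
$$H_x(u,v)=f(x-u-v)\qquad(u\ne v).$$

\begin{lemma}\label{matrix}
Let $\mathcal I$ be a set of at least $X$ consecutive integers. The operator norm of $H_x$ is at most $2j\sqrt\Gamma$ for all but $O(L2^{-j}|\mathcal I|)$ values $x\in\mathcal I$.
\end{lemma}

\begin{proof}
Let $\mathcal T\subset[1,X]$ be a set of at most $j$ integers, occupying $n_p$ residue classes modulo $p$. We have $\sum_{y<p\le z}n_p/p\le jk$. Truncating inclusion--exclusion at $m$ prime factors, we find that the proportion of $x\in\mathcal I$ with $x-\mathcal T\subset\mathcal R$ is
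$$\prod_{y<p\le z}\Big(1-\frac{n_p}p\Big)+O\Big(\frac{(jk)^m}{m!}+\frac{(jz)^m}X\Big).$$
Since $m\ll k^{15}$, we have $(jz)^m\le X^{1/2}$, and the error is $O(e^{-m})$. Moreover $n_p=|\mathcal T|$ for all but $j^2\LL$ of the primes, so the product is $\varpi^{|\mathcal T|}(1+O(j^3\LL/y))$. The proportion is therefore
\begin{equation}\label{indep}
\varpi^{|\mathcal T|}+O(e^{-m/2}).
\end{equation}

By lacunarity, the sums $u+v$ with $u<v$ in $\mathcal U$ are distinct. Let $H$ be the random matrix obtained from $H_x$ on replacing the values $1_{\mathcal R}(x-u-v)$, $u<v$, by independent Bernoulli variables of mean $\varpi$. Expanding $\operatorname{tr}H_x^j$ gives at most $(2L)^j$ terms to which \eqref{indep} applies. As $(2L)^j=e^{O(jk)}$, it follows that
$$\frac1{|\mathcal I|}\sum_{x\in\mathcal I}\operatorname{tr}H_x^j=\mathbb E\operatorname{tr}H^j+O(1).$$
A closed walk of length $j$ contributes to $\mathbb E\operatorname{tr}H^j$ only if it uses each of its edges at least twice. If such a walk visits $i$ vertices, then it has at least $i-1$ distinct edges. Hence $i-1\le j/2$, and its contribution is at most $\varpi^{i-1}$. There are at most $j^j$ patterns of coincidence among the vertices, and a pattern with $i$ vertices is realised by at most $L^i$ walks. Since $\Gamma\ge1$, we get $\mathbb E\operatorname{tr}H^j\le j^jL\,\Gamma^{j/2}$. As $j$ is even, Markov's inequality finishes the proof.
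\end{proof}

\begin{lemma}\label{low}
We have $\int_{\T\setminus\mathcal E}|U\widehat B|^2\ll XL^2k^{-3}$.
\end{lemma}

\begin{proof}
Let $T_D$ be the Chebyshev polynomial, so that $|T_D(\sin\vartheta)|=|\sin D\vartheta|$, and define
$$\psi(\xi)=\Big(\frac{T_D(|U(\xi)|/L)}{D|U(\xi)|/L}\Big)^2.$$
Then $0\le\psi\le1$ and $\psi|U|^2\le L^2/D^2$ everywhere, while $\psi\ge4/\pi^2$ outside $\mathcal E$. It suffices to bound $J=\int_\T\psi|U\widehat B|^2$.

Since $D$ is odd, $\psi$ is a polynomial of degree $D-1$ in $|U/L|^2$, and the absolute values of its coefficients sum to at most $9^D$. Let $g$ be the real function on $\Z$ with $\widehat g=\psi U\widehat B$. It is supported in $[-DX,(D+3)X]$ and satisfies $\|g\|_\infty\le9^DL\LL$. Put $g^*(n)=\sum_{u\in\mathcal U}g(n+u)$. Parseval's identity gives
\begin{equation}\label{gbounds}
J=\sum_nB(n)g^*(n),\qquad\|g\|_2^2\le J,\qquad\|g^*\|_2^2\le\frac{L^2}{D^2}J.
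\end{equation}
Write $1_{\mathcal R}=\varpi+f$. In the part involving $f$ we expand the square, bound the diagonal terms by $|f|\le1$, and substitute $x=n+u+v$ in the others. This gives
$$\sum_{n\in\mathcal R}g^*(n)^2\le\varpi\|g^*\|_2^2+L\|g\|_2^2+\sum_x\sum_{u,v\in\mathcal U}H_x(u,v)g(x-u)g(x-v).$$
Only $x\in[-DX,(D+4)X]$ contribute, and we apply Lemma \ref{matrix} to this interval. The $x$ for which the norm bound holds contribute at most $2j\sqrt\Gamma\,L\|g\|_2^2$. The other $x$ contribute
$$\ll DX\cdot L2^{-20D}\cdot L^2\|g\|_\infty^2\ll X.$$
As $B$ is supported on $\mathcal R$, Cauchy--Schwarz and \eqref{gbounds} now yield
$$J^2\ll\|B\|_2^2\Big(L\Big(\frac\Gamma{D^2}+D\sqrt\Gamma\Big)J+X\Big).$$
Solving for $J$ and inserting \eqref{Bnorm} and the size of $\Gamma$, we obtain
$$J\ll XL^2\Big(\frac{k^{10}}D+\frac{D^{3/2}k^7}{K^{1/2}}\Big)+X\LL^{1/2}\ll\frac{XL^2}{k^3}.\qedhere$$
\end{proof}

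\subsection{Completing the proof of Theorem \ref{linnik}}
By Lemma \ref{high} and Cauchy--Schwarz, the set $\mm\cap\mathcal E$ contributes
$$\ll L^2(X\LL)^{1/2}\cdot\frac\LL s\,(X\LL^{-10})^{1/2}\ll XL^2\LL^{-2}$$
to \eqref{goal}. For the complement, the standard sieve bound for prime pairs gives
$$\int_\T|U\widehat{\Lambda_X}|^2=\sum_{u,v\in\mathcal U}\sum_n\Lambda_X(n)\Lambda_X(n+u-v)\ll LX\LL+L^2X\log\LL\ll XL^2k.$$
Together with Lemma \ref{low} and Cauchy--Schwarz, this bounds the contribution of $\mm\setminus\mathcal E$ by $O(XL^2/k)$. We have proved \eqref{goal}, and hence \eqref{linnikasymp}.

The main term in \eqref{linnikasymp} is at least $NL^2/2$, whereas proper prime powers contribute $O(N^{1/2}\LL^2L^2)$ to the left side. Taking $\mathcal U=\{2^a:2\le2^a\le N/4\}$ gives the required representation of $N$.\hfill$\square$

\renewcommand{\theequation}{A-\arabic{equation}}
\setcounter{equation}{0}
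\section*{APPENDIX}
\subsection*{From exponential sums to Dirichlet polynomials}
This appendix proves Lemma \ref{characters}. We begin with a variant of Gallagher's lemma. Let $\lambda$ be a finite complex measure on $[1,2X]$, let $\gamma_0>0$, and put $T=1+X\gamma_0$. Then
\begin{equation}\label{mellin}
\int_{|\gamma|\le\gamma_0}\Big|\int e(x\gamma)\,d\lambda(x)\Big|^2d\gamma\ll\int_\R\Big|\int x^{-1/2+it}\,d\lambda(x)\Big|^2\frac{dt}{1+t^2/T^2}.
\end{equation}
By duality it is enough to bound $|\int\phi\,d\lambda|^2$, where $\|\phi\|_{L^2(\R)}=1$ and the Fourier transform of $\phi$ is supported in $[-\gamma_0,\gamma_0]$. In particular $\|\phi'\|_2\le2\pi\gamma_0$. Fix a smooth compactly supported $\eta$ equal to $1$ on $[0,2]$, and set $\Phi(v)=e^{v/2}\phi(e^v)\eta(e^v/X)$. Then $\|\Phi\|_2\ll1$, $\|\Phi'\|_2\ll T$, and
$$\int\phi\,d\lambda=\int x^{-1/2}\Phi(\log x)\,d\lambda(x).$$
Fourier inversion for $\Phi$, followed by Cauchy--Schwarz with the weight $1+t^2/T^2$, gives \eqref{mellin}.

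For a character $\chi$, write $F_\chi(\gamma)=\sum_nF(n)\chi(n)e(n\gamma)$ and
$$\mathcal A(\chi,t)=\sum_q\alpha_P(q)\chi(q)q^{-1/2+it},\qquad\mathcal B(\chi,t)=\sum_m\beta_P(m)\chi(m)m^{-1/2+it}.$$
The hybrid mean value theorem \cite[Theorem 6.4]{Mon} gives
$$\sum_{\chi\bmod r}\int_{-T'}^{T'}|\mathcal B(\chi,t)|^2\,dt\ll\Big(rT'+\frac XP\Big)\LL\qquad(T'\ge1).$$
We always have $|\mathcal A(\chi,t)|^2\ll P$. If $\chi$ is non-principal, of modulus at most $X$, and $|t|\le X^3$, then \eqref{qrh} and partial summation improve this to $O(P^{7/8})$.

Now let $r\le4X/P$ and $\gamma_0=\Delta/r$, so that $rT+X/P\ll X\Delta$. We apply \eqref{mellin} and split the $t$-integral dyadically. The range $|t|>X^3$ contributes $O(1)$, and we find that
\begin{equation}\label{nonprincipal}
\sum_{\substack{\chi\bmod r\\ \chi\ne\chi_0}}\int_{|\gamma|\le\Delta/r}|F_\chi(\gamma)|^2\,d\gamma\ll P^{7/8}X\Delta\LL=XP^{\kappa-1/8}\LL.
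\end{equation}

\subsection*{The three estimates}
(a) For a non-principal $\chi\bmod u$ and $|\gamma|\le Q/X$, we apply \eqref{qrh} and partial summation to the prime variable in $F_\chi(\gamma)$. This gives
$$F_\chi(\gamma)\ll\frac XP\,QP^{15/16}.$$
The function $F$ is supported on integers coprime to $u$, so we may expand $e(an/u)$ in characters. The principal character gives the main term, and the others give $O(XQ^2P^{-1/16})=O(XQ^{-4})$. The same argument applies to $\Lambda_X$, with error $O(Q^2X^{15/16})$.

(b) Let $\alpha^0$ be the measure $(v^{-s}-1)\,dv/\log v$ on $(P,2P]$, and put
$$F^0(\gamma)=\sum_m\beta_P(m)\int e(mv\gamma)\,d\alpha^0(v).$$
Integration by parts gives $F^0(\gamma)\ll\LL/|\gamma|$, so that $\int_{|\gamma|>W/X}|F^0|^2\ll X\LL^2/W$. By \eqref{qrh}, the transform $\int v^{-1/2+it}\,d(\alpha_P-\alpha^0)(v)$ obeys the same bounds as $\mathcal A(\chi,t)$ for non-principal $\chi$. The proof of \eqref{nonprincipal}, with $r=1$, therefore yields
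$$\int_{|\gamma|\le\Delta}|\widehat F(\gamma)-F^0(\gamma)|^2\,d\gamma\ll XP^{\kappa-1/8}\LL\ll\frac XQ.$$
Together these bounds prove (b).

(c) Let $F'$ be the restriction of $F$ to the integers coprime to $r$. At most $\LL$ primes exceeding $P$ divide $r$, so
\begin{equation}\label{coprime}
\|F-F'\|_2^2\ll X\LL/P,
\end{equation}
and it suffices to treat $F'$. Write $\xi=a/r+\gamma$ with $|\gamma|\le\Delta/r$, and let $u=r/(a,r)$. Then
$$\widehat{F'}(\xi)=\frac{\mu(u)}{\varphi(u)}\widehat{F'}(\gamma)+\frac1{\varphi(r)}\sum_{c\bmod r}e\Big(\frac{ac}r\Big)\sum_{\chi\ne\chi_0}\overline\chi(c)F_\chi(\gamma).$$
By orthogonality, the squared modulus of the second term, summed over $a\bmod r$, equals
$$\frac r{\varphi(r)}\sum_{\chi\ne\chi_0}|F_\chi(\gamma)|^2.$$
Its integral is $O(X/Q)$ by \eqref{nonprincipal}.

In the first term, the denominators $u>Q$ contribute at most
$$\|F'\|_2^2\sum_{u\mid r,\ u>Q}\frac{\mu^2(u)}{\varphi(u)}\ll XQ^{-1/3},$$
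by \eqref{rankin} with $d=r$. If $u\le Q$, then the condition $\xi\notin\MM(Q)$ forces $|\gamma|>Q/X$. By (b) and \eqref{coprime}, these denominators contribute $O(X\LL^3/Q)$. This completes the proof of Lemma \ref{characters}.

\end{document}
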